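\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\bfseries Point Sets with Only Small Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a finite set $X\subset\R^3$ in general position, let $t(X)$ be the largest number of tetrahedra in a triangulation of $X$. Edelsbrunner, Preparata and West asked in 1990 how small $t(X)$ can be for a set of $n$ points.

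We show that $\E\,t(X)\le Cn$, with an absolute constant $C$, when $X$ consists of $n$ independent uniform points in a convex body. Hence the answer to their question is $\Theta(n)$. This improves the upper bound $O(n^{5/3})$ of Brass.
\end{abstract}

\section{Introduction and main results}

Let $X\subset\R^3$ be a finite set with no four points in a plane. A triangulation of $X$ is a simplicial complex with vertex set $X$ whose union is the convex hull of $X$. Its size is the number of its tetrahedra. We write $t(X)$ for the largest size of a triangulation of $X$, and put
\[
t(n)=\min\{t(X):\ X\subset\R^3 \text{ in general position},\ \#X=n\}.
\]

In the plane all triangulations of a set have the same, linear, size. In space one set can have triangulations of both linear and quadratic size. Edelsbrunner, Preparata and West \cite{EPW} posed the problem of determining $t(n)$ and proved $t(n)\le\frac7{15}n^2+O(n)$. It is known as the MinMax triangulation problem and appears in the collection of Brass, Moser and Pach \cite{BMP}. Brass \cite{Br} obtained $t(n)=O(n^{5/3})$, which is the best published upper bound that we know. From below, Urrutia \cite{Ur} showed $t(n)>3n$ for large $n$. Aichholzer, Fabila-Monroy, Hackl, Huemer and Urrutia \cite{AFHHU} improved this to $3n+\Omega(\log n)$. These results leave open whether every set has a triangulation of superlinear size.

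We show that a random set does not, even if the triangulation is chosen after the points.

\begin{theorem}\label{th:random}
There is an absolute constant $C$ such that, for every convex body $K\subset\R^3$ and every $n\ge4$, a set $X_n$ of $n$ independent uniform points in $K$ satisfies
\[
\E\,t(X_n)\le Cn .
\]
\end{theorem}

Together with the known lower bounds, this determines the order of $t(n)$.

\begin{theorem}\label{th:minmax}
We have $t(n)=\Theta(n)$.
\end{theorem}

\begin{remark}
The constant produced by the proof is enormous. The proof is specific to dimension three, and we make no claim about higher dimensions.
\end{remark}

Scale the points to density one. In a very large triangulation most tetrahedra have tiny volume. A large facet of such a tetrahedron confines the fourth vertex to a prism of tiny volume, which is unlikely to contain a random point. Long chains of such tetrahedra should therefore be rare. There are two obstacles to this argument.

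The first is that there are too many possible starting tetrahedra for a union bound. We reduce their number by the container method of Kleitman and Winston \cite{KW}. This needs the following continuous relative of the crossing lemma of Ajtai, Chv\'atal, Newborn and Szemer\'edi \cite{ACNS}. Two triangles \emph{cross} if they are not coplanar and their relative interiors meet.

\begin{theorem}\label{th:cross}
Let $W\subset\R^3$ have volume $n$, and let $\mathcal A\subset(\R^3)^3$ be a Borel set of triangles contained in $W$, of measure $M>0$. Then some member of $\mathcal A$ crosses a subset of $\mathcal A$ of measure at least $c_0(M/n)^{3/2}$, where $c_0>0$ is an absolute constant.
\end{theorem}

The second obstacle is that a few vertices of large degree might serve in very many chains. Proposition \ref{pr:owners} will show that, apart from negligible exceptions, a vertex can use only boundedly many vertices of much larger degree.

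The proof uses that the tetrahedra fill the convex hull. We expect this to be unnecessary, but have not proved it.

\begin{conjecture}
The largest family of tetrahedra with vertices in $X_n$ and disjoint interiors has expected size $O(n)$.
\end{conjecture}

\section{Proof of Theorem \ref{th:cross}}

We work in the generality needed later, and write $|A|$ for the measure of a set $A$. A triangle is an ordered triple $T=(a,y,y')$ of non-collinear points, with \emph{apex} $a$ and \emph{base} $yy'$. A \emph{list} is a Borel set of triangles contained in $W$. Its \emph{mass} $M$ is its measure with respect to $\alpha(\dd a)\,\dd y\,\dd y'$. Here $\alpha$ is Lebesgue measure for a \emph{free} list, and counting measure on a finite set for an \emph{anchored} list. A list is \emph{$\theta$-sparse} if every member crosses a sublist of mass at most $\theta$.

We \emph{mark} a triangle by choosing $(\rho,\xi)$ uniformly in $[\frac12,1]\times[0,1]$ and setting
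\[
w=y'-y,\qquad z=a+\rho(y-a+\xi w),\qquad v=a-z .
\]
Mass extends to marked triangles. For fixed $(\rho,\xi)$ the map $(y,y')\mapsto(z,w)$ has Jacobian $\rho^3$, so $(a,z,w)$ has mass density at most $8$. Let $f(a,z)$ and $p(z)$ be the mass densities of $(a,z)$ and of $z$. Let $\P$ be the normalized mass and $\P_z$ the conditional law given $z$. A triangle \emph{at $z$} is a sample from $\P_z$. Put
\[
d(T,\tilde T)=|\det(v,w,\tilde v)|+|\det(v,w,\tilde w)|,
\]
and let $\delta(z)$ be the mean of $d$ for two independent triangles at $z$.

\begin{lemma}\label{le:cross}
A $\theta$-sparse list satisfies $\int p(z)^2\delta(z)\,\dd z\le12\,\theta M$.
\end{lemma}

\begin{proof}
Fix $T,\tilde a,\tilde w,\tilde\xi$. The equation $\tilde z=z$ determines
\[
\tilde y=\tilde a-\tilde\xi\tilde w+(z-\tilde a)/\tilde\rho
\]
as a function of $(\rho,\xi,\tilde\rho)$, with Jacobian $|\det(v,w,\tilde v)|/\tilde\rho^4$. Where the Jacobian is nonzero, this function is injective, because a line meets a transversal plane once. For interior parameter values the resulting $\tilde T$ then crosses $T$.

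Now change variables and integrate over the fixed quantities. The density of $(\rho,\xi)$ is $2$, and that of $(\tilde a,\tilde z,\tilde w,\tilde\rho,\tilde\xi)$ is $2\tilde\rho^{-3}$ on the list. The crossing pairs have mass at most $\theta M$, so
\[
\int p^2\,\E_z|\det(v,w,\tilde v)|\,\dd z\le4\theta M .
\]
If we fix $\tilde\rho$ and vary $\tilde\xi$ instead, the Jacobian is $|\det(v,w,\tilde w)|/\tilde\rho^2$. This bounds the other term by $8\theta M$.
\end{proof}

The next lemma uses the classical device of a basis of maximal determinant.

\begin{lemma}\label{le:box}
Let $T_0,\dots,T_3$ be independent, with a common law that is absolutely continuous with respect to $\P_z$. Suppose that $\E\,d(T_0,T_1)\le D/24$. Among the six vectors $v_r,w_r$, $1\le r\le3$, choose $x_1,x_2,x_3$ maximizing $R=|\det(x_1,x_2,x_3)|$. Let $\|\cdot\|$ be the maximum norm in this basis. Then with probability at least $1/8$,
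\begin{equation}\label{eq:box}
\|v_0\|,\|w_0\|\le1\quad\text{and}\quad|\det(v_0,w_0,x_r)|\le D\quad(r=1,2,3).
\end{equation}
For given $v_0$, the vectors $w_0$ satisfying \eqref{eq:box} have volume at most $8D^2/(R\|v_0\|^2)$.
\end{lemma}

\begin{proof}
Almost surely $R>0$. With probability at least $1/2$, all twelve values $d(T_r,T_s)$, $r\neq s$, are at most $D$. A triple of maximal determinant among all eight vectors omits one of the four triangles. Symmetry and Cramer's rule give the first claim.

In the chosen coordinates, all $2\times2$ minors of $(v_0,w_0)$ are at most $D/R$ in absolute value. Fix the coordinate of $w_0$ in the position where $v_0$ is largest. Each of the other two then lies in an interval of length $2D/(R\|v_0\|)$. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cross}]
Suppose that the free list $\mathcal A$ is $\theta$-sparse. Under $\P_z$ the pair $(v,w)$ has density at most $8/p(z)$. Also $\int_{\|v\|\le1}\|v\|^{-2}\dd v=24R$. Lemma \ref{le:box} with $D=24\delta(z)$ therefore gives $\frac18\le\frac8p\cdot192D^2$, that is, $\delta\ge c\sqrt p$. By Lemma \ref{le:cross} and H\"older's inequality,
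\[
12\,\theta M\ge c\int_Wp^{5/2}\ge cM^{5/2}n^{-3/2}.\qedhere
\]
\end{proof}

For anchored lists we need one more estimate. A \emph{twin} of a marked triangle is a conditionally independent copy given $(a,z)$. We denote its base vector by $w'$.

\begin{lemma}\label{le:twin}
Consider a $\theta$-sparse anchored list, and let $0<\eps<1$.
\begin{itemize}
\item[(a)] With probability at least $1-C\eps$ we have $|w|,|w'|\le|v|/\eps$ and $|\det(v,w,w')|\ge\eps^2f(a,z)$.
\item[(b)] $\P\big(f(a,z)\ge\eps p(z)\text{ and }p(z)^2\ge\theta/\eps^5\big)\le C\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
The inequality $|v|<\eps|w|$ confines $\xi$ to an interval of length $4\eps$. Given $v$ and $w$, the vectors $w'$ with
\[
|w'|\le|v|/\eps,\qquad|v\times w'|\le|v\times w|,\qquad|\det(v,w,w')|\le s
\]
lie in a box of volume $8s/\eps$. The density of $w'$ is at most $8/f$. Taking $s=\eps^2f$ and using symmetry proves (a).

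Let $q$ be the probability in (b). Two independent triangles at $z$ have the same apex with conditional probability $f/p$. Thus Lemma \ref{le:cross} and (a) give
\[
12\theta\ge\E\big(f\,|\det(v,w,w')|\big)\ge(q-C\eps)\,\theta/\eps.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{th:random} and Theorem \ref{th:minmax}}

Random points are almost surely in general position. So Theorem \ref{th:minmax} follows from Theorem \ref{th:random} and the lower bounds quoted above.

\subsection{Preliminaries}

Put $\kappa=10^{-3}$ and $\Delta_j=2^{2^j}$. We shall choose large absolute constants $k_1,g,k_2,k_3,j_0$, in this order. Constants $c,C$ may depend on the first four, but not on $j_0$. We ignore inessential rounding.

Suppose that $\E\,t(X_{n_0})>\Delta_{j_0}n_0$ for some $K$ and $n_0$. We will derive a contradiction. Scale $K$ to volume $n_0$, and let $W$ be a union of $n/n_0$ disjoint translates of $K$. In each translate take an independent sample of $n_0$ points and a largest triangulation. Let $X$ be the set of all $n$ points, and $m$ the total number of tetrahedra. We keep $n_0$ fixed and let $n\to\infty$. The abbreviation \emph{w.h.p.} means with probability tending to one in this limit.

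By the law of large numbers, w.h.p.
\begin{equation}\label{eq:m}
m\ge\Delta_{j_0}n,\qquad\text{and there are at most }Cn/\sqrt{n_0}\text{ boundary triangles.}
\end{equation}
For the second assertion we use that the convex hull of $X_{n_0}$ has at most $C\sqrt{n_0}$ vertices in expectation. Indeed, ellipsoids minimize the expected relative volume of a random polytope \cite{Gr}. By Efron's identity \cite{Ef} they maximize the expected number of vertices, and for the ball this number is $O(\sqrt{n_0})$ \cite{BL}.

The \emph{degree} of a vertex is the number of tetrahedra containing it. Links are planar, so degrees are at most $2n_0$. In particular $n_0\ge\Delta_{j_0}$. Let $j_1$ be minimal with $\Delta_{j_1}\ge2n_0$. Order the vertices by decreasing degree. The \emph{class} of the $r$th vertex is the largest $j\in[j_0,j_1]$ with $r\le n/\Delta_j$, or $j_0$ if there is none. Then
\begin{equation}\label{eq:class}
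\#\{\text{class}\ge j\}\le n/\Delta_j\quad(j>j_0),\qquad
\text{class}\le j\ \Longrightarrow\ \text{degree}\le4\Delta_j^2\,m/n .
\end{equation}
The \emph{level} of a tetrahedron is the second smallest of the classes of its four vertices.

\medskip
We organize our first moment arguments as follows. A \emph{procedure} starts with no knowledge of $X$ and makes a finite sequence of moves. It is helped by an \emph{adviser}, who knows $X$ and the triangulation. Each move is determined by the \emph{history}, which consists of the earlier answers and of the labels and positions of the points exposed so far. There are three kinds of move.
\begin{itemize}
\item[(i)] The procedure exposes the points with specified labels. This is free.
\item[(ii)] It specifies a probability measure $\pi$. The adviser answers with a random element whose law is at most $\beta\pi$. This costs $\log\beta$. For example, announcing one of $\beta$ possibilities costs $\log\beta$.
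\item[(iii)] It specifies a Borel set $A\subset J\times(\R^3)^r$, where $J$ is finite and carries counting measure. An element is \emph{admissible} if its last $r$ entries are distinct unexposed points of $X$. The adviser selects uniformly among some $q$ admissible elements, and the selected points are exposed. This costs $\log(|A|/q)$, which may be negative.
\end{itemize}
When a move is repeated, the adviser says each time whether to continue, at cost $\log2$. The following is a form of the likelihood ratio inequality going back to Ville \cite{Vi}.

\begin{lemma}\label{le:cost}
The total cost is at most $-x$ with probability at most $e^{-x}$.
\end{lemma}

\begin{proof}
Weight every possible run by the product of the measures $\pi$ from moves (ii) and the factors $1/|A|$ from moves (iii). Given $X$, the mean of $e^{-\mathrm{cost}}$ is at most the total weight of all runs. Along a fixed run the unexposed points are independent, with densities summing to at most one. So $A$ has at most $|A|$ admissible elements in expectation. Integrating from the last move backwards shows that the expected total weight is at most one. Apply Markov's inequality.
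\end{proof}

To \emph{clean} $A$ means to repeat move (iii) while $A$ has more than $10|A|$ admissible elements. Each such move costs less than $-1$. If the previous cost is at most $\tau$, where $\tau$ is proportional to $n$, then w.h.p.\ cleaning ends within $2\tau$ moves.

Our main use of Lemma \ref{le:cost} is the following. Suppose that the unexposed points have been coloured $1,\dots,k$. A \emph{scheme} consists of a probability measure $\pi$ on a space of \emph{instructions}, determined by the history, together with a decoding rule. For each $r\le k$ the rule produces a point $z_r$ and a set $A_r$ that is star-shaped about $z_r$. For this it may use the history, the instruction, and the positions of the points of colours less than $r$.

A \emph{witness} with parameters $\Delta,C_1,C_2$ is a probability measure $\nu$ on tuples consisting of an instruction and points $u_1,\dots,u_k$, with the following properties.
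\begin{itemize}
\item[(W1)] The point $u_r$ has colour $r$ and lies in $A_r$. Each value of $u_r$ has probability at most $\Delta^{C_1}/n$.
\item[(W2)] The law of the instruction is at most $\Delta^{C_2}\pi$.
\item[(W3)] For each $r$, one of two alternatives holds. The first is that always $|A_r|\le\Delta^{-\kappa}$. The second is that always $|A_r|\le\Delta^\kappa$, that $u_r$ takes at most $n/\Delta$ values, and that every $U$ with $|U|\le n\Delta^{-0.9}$ satisfies
\[
\nu\big(U\text{ contains more than the fraction }\Delta^{-3\kappa}\text{ of the segment }[z_r,u_r]\big)\le\Delta^{-\kappa}.
\]
\end{itemize}

\begin{lemma}\label{le:witness}
For all $C_1,C_2$ there is $k=k(C_1,C_2)$, with $k=1$ if $C_2=\kappa/200$, such that the following holds for large $\Delta$. If the cost so far is at most $n/\Delta^{C_1+2}$, then w.h.p.\ a given scheme has no witness.
\end{lemma}

\begin{proof}
Let $h=1$ if $C_2=\kappa/200$, and $h=\lceil40C_2/\kappa\rceil+1$ otherwise. Suppose that there is a witness. Lemma \ref{le:flat} in the appendix provides a set $I$ of $h$ indices, an integer $t\ge n/\Delta^{C_1+1}$ and a law $\nu'\le\Delta^{\kappa/100}\nu$. Under $\nu'$, each $u_r$ with $r\in I$ is within total variation distance $1/100$ of a uniform law on $t$ points.

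We continue the procedure. The adviser announces $I$, $t$ and the alternatives in (W3). She draws two independent samples of size $t$ from $\nu'$ and reveals their instructions. We treat the indices $r\in I$ in increasing order, first exposing all colours less than $r$.

Let $U$ and $U'$ be the unions of the sets $A_r$ of the first and second sample. Under the second alternative, we keep in $U'$ only those $x\in A_r\cap U$ for which $U$ contains at most the fraction $\Delta^{-3\kappa}$ of $[z_r,x]$. On each ray from $z_r$ these points occupy at most this fraction of $A_r$. Their volume is thus at most $3\Delta^{-3\kappa}|A_r|$. Hence $|U'|\le t\Delta^{-\kappa}$ under either alternative.

W.h.p.\ each sample covers at least $0.6t$ of the $t$ points, so at least $0.2t$ points occur in both. Under the second alternative $t\le2n/\Delta$, and so $|U|\le n\Delta^{-0.9}$. The second sample is independent of $U$. By (W3), at most $t\Delta^{-\kappa/2}$ of its members violate the segment condition in expectation.

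Thus, with probability at least $1/2$, every $U'$ contains $0.15t$ points of the relevant colour. The adviser selects $t/20$ of them, each among at least $t/10$. The total cost is at most
\[
\Big(2C_2+\frac\kappa{50}-\frac{h\kappa}{20}\Big)t\log\Delta+O(ht)\le-t .
\]
Lemma \ref{le:cost} completes the proof.
\end{proof}

To obtain the colours, we usually colour the unexposed points at random with $0,\dots,k$, which is free, and expose colour $0$. We then condition $\nu$ on the event that each $u_r$ has colour $r$ and that certain other points are exposed. If this event has average probability at least $2\beta$, then it has $\nu$-probability at least $\beta$ for at least a fraction $\beta$ of the colourings. Since $\beta$ will not depend on $n$, this suffices to contradict Lemma \ref{le:witness}.

\subsection{Proof of Theorem \ref{th:random}: lists of triangles}

Call the ordered triangles of the triangulation \emph{real}. Real triangles do not cross. Put $N_j=\lceil2^{j/5}\rceil$. We run one main procedure in stages $i=N_{j_1}+2g,\dots,j_0$, in decreasing order. At stage $i$ we write
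\[
V=\Delta_i,\qquad l=i+g,\qquad\Delta=\Delta_l=V^{2^g}.
\]
This stage constructs a free list $\cR_i$ and an anchored list $\cD_i$. The real triangles \emph{relevant} to $\cR_i$ are those with all classes at most $i$. Those relevant to $\cD_i$ have an apex of class at least $l$ and base vertices of class at most $i$.

Both constructions use the Kleitman--Winston \emph{sieve} with a threshold $\theta$. For a list of initial mass $M$, put $M^*=\max(M,n)$. Call a member \emph{heavy} if it crosses mass more than $\theta$ of the current list. While at least $M^*/\theta$ relevant triangles are heavy and admissible, the adviser selects one, and all members crossing it are deleted. Afterwards all heavy members are deleted. There are at most $M^*/\theta$ selections, each costing at most $\log(2\theta)$. The result is $\theta$-sparse, and at most $M^*/\theta$ admissible relevant triangles are lost.

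\emph{The list $\cR_i$.} Start with all triangles in $W$. While $M>nV^{24}$, sieve with $\theta=\frac12c_0(M/2n)^{3/2}$. By Theorem \ref{th:cross}, each round at least halves the mass. The total cost is at most $CnV^{-12}\log V$. Next delete all triangles with apex $x$ whenever their bases have measure more than $V^{36}$. These points $x$ form a set of volume at most $nV^{-12}$. Clean this set and the list.

\emph{The list $\cD_i$.} It is empty if $l>j_1$. Otherwise the adviser announces the vertices of class $l$, at cost at most $(n/\Delta)\log(e\Delta)$, and they are exposed. Start with $\cD_{i+1}$. Add the members of $\cR_l$ whose apex has class $l$ and was unexposed at the end of stage $l$. By Proposition \ref{pr:owners} below, applied to stage $i+1$, the initial mass is at most $n\Delta^{36}$.

In each round, delete the apexes of class $l$ that carry mass more than $\Delta^4M^*/n$, and sieve with threshold $V^{12}M^*/n$. Stop after the first round that fails to halve $M^*$. There are at most $C\log V$ rounds. In terms of the final mass,
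\begin{equation}\label{eq:D}
\begin{gathered}
\cD_i\text{ is $\theta$-sparse with }\theta=2V^{12}M^*/n,\\
\text{and each apex of class $l$ carries mass at most }2\Delta^4M^*/n .
\end{gathered}
\end{equation}
Finally, clean $\cD_i$ and the sublist in Proposition \ref{pr:owners}(c).

The positive costs up to the end of stage $i$ sum to at most $n/V^{11}$. Hence w.h.p.\ at most $n/V^{10}$ points have been exposed. By \eqref{eq:class}, each of the two lists contains all but $m/V^6$ of its relevant triangles. Both lists are \emph{closed}: with a triangle they contain every subtriangle with the same apex.

\subsection{Proof of Theorem \ref{th:random}: vertices of large degree}

\begin{proposition}\label{pr:owners}
Put $k_2=gk_1+1$. W.h.p., for every $i$, the list $\cD_i$ has mass at most $nV^{13}$. Moreover, the lists constructed so far determine sets $\Omega^i_a\subset W$, for the vertices $a$ of class at least $i+g$, such that:
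\begin{itemize}
\item[(a)] no point lies in more than $k_2$ of them;
\item[(b)] the marked triangles of $\cD_i$ with $z\notin\Omega^i_a$ have mass at most $nV^{-75}$;
\item[(c)] the triangles $(a,y,y')\in\cD_i$ with $y\notin\Omega^i_a$ have mass at most $nV^{-12}$.
\end{itemize}
\end{proposition}

We use downward induction on $i$, and may assume $l\le j_1$. The numbers $M^*$ and $\theta$ are those in \eqref{eq:D}. We apply Lemma \ref{le:witness} to the history at the end of the earlier stage $l$, whose cost is at most $n/\Delta^{11}$. The later stages serve only to exhibit a witness. The adviser can simulate them privately, so their cost is not charged.

\subsubsection{Apexes of one class}

Here $f,p,\P_z$ refer to the part of $\cD_i$ with apexes of class $l$. Let $\chi(z)$ be the $\P_z$-probability that the apex is not among the $k_1$ most likely ones.

\begin{lemma}\label{le:one}
W.h.p.\ the following hold.
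\begin{itemize}
\item[(a)] The marked triangles with $p(z)\ge\Delta^{1/2}M^*/n$ have mass at most $\Delta^{-1/25}M^*$.
\item[(b)] If $|U|\le n\Delta^{-0.9}$, then the marked triangles for which $U$ contains more than the fraction $\Delta^{-3\kappa}$ of $[z,a]$ have mass at most $\Delta^{-10\kappa}M^*$.
\item[(c)] $\int\chi p\le3\Delta^{-\kappa/20}M^*$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k=k(5,150)$, $k'=10(k+4)^2$ and $k_1=32k'$. We begin with a construction that will be used twice. Suppose that $\gamma\in\{1/20,\kappa/20\}$, $\beta>0$ and $G\subset W$ satisfy
\begin{equation}\label{eq:G}
\int_Gp\ge\Delta^{-\gamma}M^*,\qquad\chi\ge\Delta^{-\gamma}\ \text{ and }\ p\ge\beta M^*/n\ \text{ on }G .
\end{equation}
Put $\vartheta=\Delta^{9\gamma}\beta^{-3}$. We construct a scheme and a law satisfying (W1) and (W2), with $|A_r|\le\vartheta$.

Let $\bar p$ be the density of $z$ for the list $\cR_l$ anchored at all of $X$. Its integral is at most $n\Delta^{36}$. Remove from $G$ the points with $\bar p>\Delta^{37}p$ or $p\delta>48\theta\Delta^\gamma$. By Lemma \ref{le:cross}, mass at least $\frac12\Delta^{-\gamma}M^*$ remains. Choose $z\in G$ with density proportional to $p$.

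Truncate the $\P_z$-probability of each apex at $\chi(z)/k_1$. Probability at least $\chi(z)$ is left. Normalizing gives a law $\P_z'\le\Delta^\gamma\P_z$ under which each apex has probability at most $1/k_1$. Apply Lemma \ref{le:box} to this law with $D=24\cdot48\,\theta\Delta^{3\gamma}/p$. Given $z,T_1,T_2,T_3$, let $q(a)$ be the probability that $T_0$ has apex $a$ and satisfies \eqref{eq:box}. For large $g$ we have $\theta^2/p^3\le4V^{24}\beta^{-3}\le\Delta^\gamma\beta^{-3}$. Therefore
\begin{equation}\label{eq:q}
q(a)\le\frac1{k_1},\qquad
q(a)\le\frac{8\Delta^\gamma}p\cdot\frac{8D^2}{R\|a-z\|^2}\le\frac{C\Delta^{-\gamma}\vartheta}{R\|a-z\|^2}.
\end{equation}

Partition the unit ball of $\|\cdot\|$ into cells. One cell is the largest ball of dyadic radius at most one and volume at most $\vartheta$. Cut each remaining dyadic shell, of outer radius $s$, by $\lceil8s^3R/\vartheta\rceil$ cones of equal volume. For every cell, the union of the segments from $0$ to its points has volume at most $\vartheta$.

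Call a cell \emph{poor} if one apex carries more than the fraction $1/k'$ of its $q$-mass. By \eqref{eq:q}, the poor cells have total $q$-mass at most
\[
\frac{k'}{k_1}+Ck'\sum_s\frac{s^3R}{\vartheta}\cdot\frac{\Delta^{-\gamma}\vartheta}{Rs^2}\le\frac1{16}.
\]
Condition on the event, of probability at least $1/16$, that \eqref{eq:box} holds and the cell of $v_0$ is not poor. Draw $u_1,\dots,u_k$ independently from $q$ conditioned on this cell. With probability at least $1/2$ they differ from each other and from the four apexes. Condition on this. Then colour at random, requiring that the four apexes be exposed.

The instruction is $(z,T_0,\dots,T_3)$. Each $z_r$ equals $z$, and $A_r$ is the union of the segments from $z$ to the cell of $v_0$, translated by $z$. The law of $(z,u_r)$ is at most $\Delta^{3\gamma}/M^*$ times the mass distribution of $(z,a)$. So \eqref{eq:D} gives (W1) with $C_1=5$.

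To define $\pi$, anchor $\cR_l$ at the exposed points, choose $z$ according to the normalized mass, and take four independent triangles at $z$. The density of $z$ in this list is at most $\bar p$. Hence the law of our instruction has $\pi$-density at most
\[
C\Delta^{5\gamma}\,\frac{n\Delta^{36}}{M^*}\Big(\frac{\bar p}p\Big)^3\le\Delta^{150}.
\]
This completes the construction.

Suppose that (a) fails. Lemma \ref{le:twin}(b) with $\eps=\Delta^{-1/10}$ shows that the integral of $\chi p$ over the region in (a) is at least $(\Delta^{-1/25}-C\Delta^{-1/10})M^*$. Thus \eqref{eq:G} holds for some $G$ with $\gamma=1/20$ and $\beta=\Delta^{1/2}$. Then $\vartheta\le\Delta^{-\kappa}$, and we have a witness. This proves (a).

For (b), put $\eta=\Delta^{-4\kappa}$. By (a), the mass with $z\in U$ is at most $2\Delta^{-40\kappa}M^*$. Shrinking triangles towards their apexes by a factor $s\in[\eta,1]$ keeps them in the list and multiplies mass by $s^6$. So the mass with $a+s(z-a)\in U$ is at most $2\eta^{-6}\Delta^{-40\kappa}M^*$. Integrate over $s$ and apply Markov's inequality. The mass for which the fraction exceeds $2\eta$ is at most $2\eta^{-7}\Delta^{-40\kappa}M^*$, which proves (b).

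If (c) fails, then \eqref{eq:G} holds for some $G$ with $\gamma=\kappa/20$ and $\beta=\Delta^{-\gamma}$. Now $\vartheta\le\Delta^\kappa$, and (b) gives the second alternative of (W3). Again we have a witness.
\end{proof}

For $a$ of class $l$, let $\Omega_a$ be the set of points at which $a$ is among the $k_1$ most likely apexes. Together with the sets $\Omega_a^{i+1}$, these sets have overlap at most $2k_2$. Suppose that the whole list $\cD_i$ has mass $M\ge n$. By Lemma \ref{le:one}(c) and induction, all but a fraction $1/V$ of its marks lie in the set of their apex. Hence, for a small constant $\eps$, most of its mass satisfies $f\ge\eps p$ and $p\ge\eps M/n$. Lemma \ref{le:twin}(b) gives $(\eps M/n)^2\le\theta/\eps^5$. Therefore
\begin{equation}\label{eq:mass}
M^*\le nV^{13}.
\end{equation}

\subsubsection{Apexes of distant classes}

Now $f,p,\P$ refer to the part of $\cD_i$ whose apexes have class $l$ or class at least $l+g$. For the latter apexes put $\Omega_a=\Omega_a^l$. Their triangles belong to $\cD_l$. Let $G$ be the set of points $z$ at which $f(a,z)\ge V^{-80}$ for two different apexes of class at least $l+g$.

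\begin{lemma}\label{le:far}
W.h.p.\ the marked triangles with apex of class $l$ and $z\in G$ have mass at most $nV^{-80}$.
\end{lemma}

\begin{proof}
Suppose not. Write $A\lesssim B$ if $A\le V^{O(1)}B$, with an exponent independent of $g$. An estimate holds \emph{typically} if, for every fixed $e$, it holds with suitable exponents outside an event of probability $V^{-e}$. Conditional density bounds are understood after discarding such an event. Only finitely many values of $e$ are used. We choose $g$ afterwards, so that all resulting powers of $V$ are below $\Delta^{\kappa/200}$.

By assumption and \eqref{eq:mass}, the mass of our list is within a factor $V^{O(1)}$ of $n$, and $\theta\lesssim1$. Typically $z\in\Omega_a$. Bounded overlap then gives, typically, $f\gtrsim1$ and $f/p\gtrsim1$. Lemma \ref{le:twin}(b) gives $p\lesssim1$. By Lemma \ref{le:cross}, typically $d\lesssim1$ for independent triangles at $z$, and also for twins.

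\emph{Step 1: triangles at one point have comparable shapes.}
Call two symmetric convex bodies \emph{comparable} if each lies in a $V^{O(1)}$-dilate of the other. This holds if both have volume $\gtrsim1$ and lie in a symmetric convex body of volume $\lesssim1$. Let $Q(T)$ be the sum of $T-T$ and the centred normal segment of length $2/\mathrm{area}(T)$. Its volume is $12$.

By Lemma \ref{le:twin}(a), a twin typically satisfies
\[
|w|,|w'|\lesssim|v|,\qquad1\lesssim|\det(v,w,w')|\lesssim1 .
\]
Subject to these bounds, the vectors $w$ with $|v\times w|\le\eps|v\times w'|$ have volume $\lesssim\eps$. So typically $|v\times w'|\lesssim|v\times w|$. Then $v,w,w'$ lie in a $V^{O(1)}$-dilate of $Q(T)$. Hence the symmetric parallelepiped that they span is comparable to $Q(T)$.

Take two independent triangles at $z$, with twins, and let $v$ be the longer of the two apex vectors. Typically both parallelepipeds lie in
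\[
\{x:\ |x|\lesssim|v|,\ |\det(v,w,x)|\lesssim1,\ |\det(v,w',x)|\lesssim1\}.
\]
This body has volume $\lesssim1$. So the two bodies $Q$ are typically comparable.

\emph{Step 2: few apexes occur nearby.}
Choose a random triangle $T$ with two independent marks $z_0,z$. Independently choose $T_0$ at $z_0$ and $T',T''$ at $z$. Let $a,a',u$ be the apexes of $T,T',T''$. Typically all four triangles lie in $Q^*=z_0+V^{O(1)}Q(T_0)$.

Let $E_0$ be the event that $a\ne a'$ have class at least $l+g$ and that $u$ has class $l$. Our assumption on $G$ and the typical bound $p\lesssim1$ give $\P(E_0)\gtrsim1$.

Given $(z_0,T_0,a)$, the point
\[
z=a+\frac\rho{\rho_0}(z_0-a)+\rho(\xi-\xi_0)w
\]
has density $\lesssim1$, since $w$ does and typically $|\xi-\xi_0|\gtrsim1$. Likewise, a second mark of $T'$ has density $\lesssim1$ given $(z_0,T_0,z,a')$. It typically lies in $\Omega_{a'}\cap Q^*$. Thus typically $|\Omega_{a'}\cap Q^*|\gtrsim1$. By bounded overlap, this leaves $\lesssim1$ candidates for $a'$ given $(z_0,T_0)$.

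When $a\ne a'$, let $r(x)$ be the distance of $x$ from the line $aa'$, and put $h(x)=\lfloor\log_2r(x)\rfloor$. Apply the density bound for $z$ to each candidate $a'$. It shows that typically $r(z)\gtrsim\max_{Q^*}r$. Hence there are $\lesssim1$ candidates for $(a',h(z))$ given $(z_0,T_0,a)$.

\emph{Step 3: a thin wedge contains little of $\Omega_a\cap\Omega_{a'}$.}
Let $S(z,\omega)$ consist of the points $x$ with $h(x)=h(z)$ whose angle about the line $aa'$ differs from that of $z$ by less than $\omega$. Let $\lambda$ be the width of $Q^*$ in the direction normal to the plane $aa'z$.

Given $(z,a,a',T'')$, the base vectors of $T$ and $T'$ have density $\lesssim1$. They typically lie in a $V^{O(1)}$-dilate of $Q(T'')$. So their components in this normal direction are typically $\gtrsim\lambda$. Also, their parameters $\xi$ typically have distance $\gtrsim1$ from $0$ and $1$. Moving from $z$ parallel to the two bases, we find $\omega\gtrsim\lambda/r(z)$ with the following property. Every half-plane about $aa'$ within angle $\omega$ of $z$ meets the relative interiors of $T$ and $T'$, in points $b$ and $b'$ with $r(b),r(b')\ge r(z)/2$.

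Let $Z=\{x:f(a,x),f(a',x)\gtrsim1\}$, with a threshold for which typically $z\in Z$. We claim that
\begin{equation}\label{eq:Z}
|Z\cap S(z,\omega)|\lesssim1 .
\end{equation}
For $x\in S(z,\omega)$, work in its half-plane and call the direction of $a'-a$ upward. Note that $r(x)\le2r(z)$. If $x$ lies more than $10|a'-a|$ below the ray from $a$ through $b$, then the open segments $a'x$ and $ab$ meet. Almost every triangle with apex $a'$ and mark $x$ then crosses $T$. By sparseness, such points $x\in Z$ have volume $\lesssim\theta\lesssim1$. Points more than $10|a'-a|$ above the ray from $a'$ through $b'$ are treated in the same way, using $T'$. All other points lie in a $V^{O(1)}$-dilate of $Q^*$. This proves \eqref{eq:Z}.

For fixed $a,a',h$, project Lebesgue measure on $Z$ and on $\Omega_a\cap\Omega_{a'}$ to the circle of angles. Apply the weak type inequality for the centred maximal function of the second measure with respect to the first. Summed over $a,a',h$, the points $z\in Z$ for which
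\[
|\Omega_a\cap\Omega_{a'}\cap S(z,\omega')|>\beta\,|Z\cap S(z,\omega')|\quad\text{for some }\omega'
\]
have volume at most $Ck_2^2n/\beta$. The triple $(a,a',z)$ has density $\lesssim1/n$. So on $E_0$ we typically have
\begin{equation}\label{eq:wedge}
|\Omega_a\cap\Omega_{a'}\cap S(z,\omega)|\lesssim1 .
\end{equation}

\emph{Step 4: the witness.}
Let $E$ be the intersection of $E_0$ with all the typical events above, so that $\P(E)\gtrsim1$. Condition on $E$ and on the label $(z_0,T_0,a,a',h(z))$. By Step 2, for labels carrying at least half of $\P(E)$, the conditional density of $z$ is $\lesssim1$. Keep these labels, and draw two more conditionally independent copies $x_1,x_2$ of $z$.

Cover $Q^*$ by $\lesssim1$ translates of $V^{-O(1)}Q(T_0)$. Take them so small that a translate containing $z$ lies within angle $\omega$ of $z$. With probability $\gtrsim1$, all three points lie in one translate. By Step 1, the vector $a-z$ has length $\gtrsim1$ in the norm of $Q(T_0)$. By the density bound we may therefore also require, still with probability $\gtrsim1$, that
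\[
|\det(a-z,x_1-z,x_2-z)|\gtrsim1 .
\]
Condition on these events. The parallelepiped spanned by these three vectors is comparable to $Q(T_0)$. So a fixed $V^{O(1)}$-dilate of it, centred at $z$, contains $u$ and has volume $\lesssim1$.

Use one colour. Take this dilate as $A_1$, put $z_1=z$ and $u_1=u$, and let $(a,a',z,x_1,x_2)$ be the instruction. Its density is $\lesssim1/n$. Let $\pi$ be uniform on the tuples with
\[
z\in\Omega_a\cap\Omega_{a'},\qquad x_1,x_2\in\Omega_a\cap\Omega_{a'}\cap S(z,\omega^*),
\]
where $\omega^*$ is the largest angle for which the bound \eqref{eq:wedge} holds. This set of tuples is known at the end of stage $l$. It has measure $\lesssim n$ and contains our instructions. So (W2) holds with $C_2=\kappa/200$. Property (W1) with $C_1=5$ follows from \eqref{eq:D}, and (W3) follows from Lemma \ref{le:one}(b). Lemma \ref{le:witness} completes the proof.
\end{proof}

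\subsubsection{Proof of Proposition \ref{pr:owners} and consequences}

The mass bound is \eqref{eq:mass}. For $a$ of class $l$, put $\Omega_a^i=\Omega_a\setminus G$. For higher classes put $\Omega^i_a=\{z\in\Omega_a^{i+1}:f(a,z)\ge V^{-80}\}$.

Consider a point in a set of class $l$. It lies in at most $k_1$ sets from each of the classes $l,\dots,l+g-1$, and in at most one further set. For all other points (a) holds by induction. The mass in (b) is at most
\[
nV^{-150}+k_2nV^{-80}+3\Delta^{-\kappa/20}M^*+nV^{-80}\le nV^{-75}.
\]

For (c), let $s=V^{-26}$ and $(\rho,\xi)\in[1-s,1]\times[0,s]$. The map $(a,y,y')\mapsto(a,z,y')$ sends the closed list $\cD_i$ injectively into itself, with Jacobian in $[1-6s,1]$. Its image therefore misses mass at most $6sM^*$. Averaging over $(\rho,\xi)$ and using (b), we bound the mass in (c) by
\[
6sM^*+nV^{-75}/(2s^2)\le nV^{-12}.
\]
This proves the proposition.\qed

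\medskip
Call a triangle spanned by $X$ \emph{listed at stage $i$} if it was admissible for $\cR_l$ or for $\cD_i$ after that list was cleaned. There are at most $n\Delta^{25}$ such triangles. A tetrahedron is \emph{nameable at stage $i$} if two of its facets are listed with a common base, and this is the base of at most $\Delta^{26}$ listed triangles. Whatever further points are exposed, the procedure can then write down a \emph{catalogue} of at most $n\Delta^{51}$ tetrahedra that contains every nameable one with exposed vertices.

\begin{lemma}\label{le:conseq}
W.h.p.\ the following hold for $j_0\le i\le N_{j_1}+g$.
\begin{itemize}
\item[(a)] All but $m/\Delta_i^5$ tetrahedra have this property: if $a,b,b'$ are distinct vertices, $a$ has class at least $i+g$, and $b,b'$ have class at most $i$, then $b\in\Omega^i_a$.
\item[(b)] At most $m/\sqrt{\Delta_i}$ tetrahedra of level $i$ have a vertex of class at least $i+2g$.
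\item[(c)] All but $m/\Delta_i$ tetrahedra of level at most $i$ are nameable at stage $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the construction of $\cD_i$, Proposition \ref{pr:owners}(c) and cleaning. For (c), at most $n/\Delta$ bases carry more than $\Delta^{26}$ listed triangles. By \eqref{eq:class}, those with a vertex of class at most $i$ lie in at most $4V^2m/\Delta$ tetrahedra. The remaining exceptions come from lost triangles and exposed vertices.

For (b), order the vertices $u_0,u_1,u_2,u_3$ by class, and discard the exceptions in (a) for $i$ and $i+g$. There are at most $m/\Delta_i$ vertices of class at least $i$. For $i=j_0$ this uses \eqref{eq:m}.

If $u_2$ has class at least $i+g$, then $u_1\in\Omega^i_{u_2}\cap\Omega^i_{u_3}$. A triangle lies in at most two tetrahedra, so this gives at most $2k_2^2m/\Delta_i$ tetrahedra. Otherwise $u_1,u_2\in\Omega^{i+g}_{u_3}$. The link of $u_3$ is planar. So it has at most three times as many such edges $u_1u_2$ as there are vertices of class at least $i$ in $\Omega^{i+g}_{u_3}$. Summing over $u_3$ gives at most $6k_2m/\Delta_i$ tetrahedra.
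\end{proof}

\subsection{Proof of Theorem \ref{th:random}: trees of tetrahedra}

Add to the dual graph one node for the exterior, and weight each edge by the area of its triangle. Take a spanning tree of maximal weight, rooted at the exterior. Each tetrahedron has a \emph{parent facet} and at most three children.

\begin{lemma}\label{le:tree}
Let $L\ge2$. At most $4m/L$ tetrahedra have a facet whose area is more than $L^2$ times that of their parent facet.
\end{lemma}

\begin{proof}
Let $\sigma$ be such a tetrahedron, with parent facet of area $A$. Let $\Gamma(\sigma)$ be the set of nodes reachable from $\sigma$ through facets of area more than $LA$. By maximality, every edge leaving the subtree of $\sigma$ has weight at most $A$. So $\Gamma(\sigma)$ lies in this subtree.

Suppose that two such sets meet, with $\sigma\ne\sigma'$ and $A\ge A'$. Then $\Gamma(\sigma)\subset\Gamma(\sigma')$, so $\sigma$ is a descendant of $\sigma'$. A path in $\Gamma(\sigma')$ leaves the subtree of $\sigma$, whence $A>LA'$.

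Thus the sets containing a given tetrahedron form a chain. The $r$th set in the chain has a facet of area more than $L^{r+1}A_r$, while its boundary facets have area at most $LA_r$. Projecting onto the plane of the large facet shows that this set has at least $L^r/2$ members. Hence the number of sets is
\[
\sum_{\sigma'}\ \sum_{\Gamma\ni\sigma'}\frac1{\#\Gamma}\le m\sum_{r\ge1}\frac2{L^r}\le\frac{4m}L.\qedhere
\]
\end{proof}

Fix $j\in[j_0,j_1]$, and write $N=N_j$ and $L=\exp(N^3)$. Note that $N\ge j+2g$ and $L^{8N}\le\Delta_j^\kappa$.

For a triangle $\tau$, let the prism $\Pi(\tau,s)$ consist of the points $x$ with two properties. The tetrahedron spanned by $\tau$ and $x$ has volume at most $s$, and the orthogonal projection of $x$ to the plane of $\tau$ has barycentric coordinates in $[-L^2,L^2]$. Then $|\Pi(\tau,s)|\le48L^4s$. Suppose that a tetrahedron has volume at most $s$ and parent facet $\tau$, and is not exceptional in Lemma \ref{le:tree}. Then its fourth vertex lies in $\Pi(\tau,s)$.

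\begin{lemma}\label{le:rich}
Put $i=N+g$. W.h.p.\ there is a set $B\subset X$ with $\#B\le n/\Delta_i^8$ and the following property. For every facet $\tau$ of a tetrahedron nameable at stage $i$, the prism $\Pi(\tau,L)$ contains fewer than $L^7$ points of $X\setminus B$.
\end{lemma}

\begin{proof}
Take a maximal family of disjoint $L^7$-element subsets of $X$, each contained in one of these prisms. If it has fewer than $q=n/\Delta_i^9$ members, let $B$ be its union.

Otherwise continue the procedure after stage $i$ by exposing each point with probability $1/2$. At most $n/\Delta_i^{10}$ points were exposed before. So, with probability bounded below, $cq$ members have their tetrahedron exposed and retain $r=L^7/4$ unexposed points. Apply move (iii) to the tuples consisting of a catalogue tetrahedron, one of its facets, and $r$ points in the prism. The adviser can answer $cq/2$ times, each time among at least $cq\,r!/2$ elements. Since $r\gg\log\Delta_{i+g}$, each move costs at most
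\[
\log\frac{Cn\Delta_{i+g}^{51}L^{6r}}{q\,r!}\le-r .
\]
The total cost is at most $-cq$. By Lemma \ref{le:cost}, this case has probability tending to zero.
\end{proof}

A \emph{$j$-pattern} is a connected set of at most $N$ tetrahedra in the tree with three properties. All its levels are at most $N$, its top node has level at most $j$, and at least $k_3$ of its nodes have level $j$.

\begin{lemma}\label{le:pattern}
W.h.p.\ there is a set $Y_j$ of at most $m\exp(-N^3/2)$ tetrahedra, all of level at most $N$, that meets every $j$-pattern. It contains every child of the exterior of level at most $N$.
\end{lemma}

\begin{proof}
Among the tetrahedra of level at most $N$, first put into $Y_j$ those that
\begin{itemize}
\item are children of the exterior, have volume more than $Ln/m$, or are exceptional in Lemma \ref{le:tree};
\item are exceptional in Lemma \ref{le:conseq}(a) for $i=N$, in (b) for $i=j$, or in (c) for $i=j+2g$ or $i=N+g$;
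\item have a vertex of class less than $N+g$ in $B$;
\item have a vertex of class less than $j+2g$ that is exposed by the end of stage $j+2g$.
\end{itemize}
There are at most $Cm/L$ of these. For the children of the exterior, use \eqref{eq:m} and $N^3\le C(\log n_0)^{3/5}$. Take a maximal family of disjoint $j$-patterns avoiding them. If it has fewer than $m/L$ members, add their nodes to $Y_j$, and we are done.

Otherwise we construct a witness after stage $j+2g$, with
\[
\Delta=\Delta_j,\qquad C_1=2^{2g+1},\qquad C_2=53\cdot2^{3g}.
\]
The adviser first announces $B$. The cost then remains below $n/\Delta_{j+2g}^{10}\le n/\Delta^{C_1+2}$. Put $k=k(C_1,C_2)$ and $k_3=2(k+4)^3$.

Every node of level $j$ in our patterns has a facet with all classes in $[j,j+2g)$. A triangle lies in at most two tetrahedra. So each pattern has $k$ vertices of these classes outside its top tetrahedron. Order its nodes so that parents precede children, and call these vertices $u_1,\dots,u_k$ in order of first appearance. Let $\sigma_r$ be the first node containing $u_r$, and let $\tau_r$ be its parent facet.

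Colour at random, requiring that all other vertices of the pattern be exposed. By the pigeonhole principle, also fix the set of indices $r$ with $|\sigma_r|\le\Delta^{-2\kappa}$. With probability bounded below independently of $n$, at least $m\Delta^{-\kappa}$ patterns remain. Choose one uniformly, and choose $z_r$ uniformly in $\tau_r$. Put $A_r=\Pi(\tau_r,\Delta^{-2\kappa})$ for the indices just fixed, and $A_r=\Pi(\tau_r,L)$ for the others.

The instruction names the top node in the catalogue. For each later node it gives the parent facet $\tau$ and describes the fourth vertex $x$, as follows.
\begin{itemize}
\item If $x$ has class at least $N+g$, then $\tau$ has two vertices of class at most $N$. Give one of them, $b$, and the index of $x$ among the at most $k_2$ vertices $a$ with $b\in\Omega_a^N$.
\item Otherwise give the colour of $x$, with $0$ for exposed points, and its index among the points of that colour in $\Pi(\tau,L)\setminus B$. This index is less than $L^7$.
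\end{itemize}
The instruction also records the choice of prisms and the barycentric coordinates of the $z_r$. All vertices appearing before $u_r$ have colour less than $r$, so $z_r$ and $A_r$ can be decoded as required.

The discrete part of the instruction has at most $n\Delta_{j+3g}^{51}L^{8N}$ possible values, and it determines the pattern. So (W2) holds for the uniform measure $\pi$. Property (W1) follows from \eqref{eq:class} and the disjointness of the patterns.

If $|\sigma_r|\le\Delta^{-2\kappa}$, then $|A_r|\le\Delta^{-\kappa}$. By \eqref{eq:m}, this is always the case when $j=j_0$. For the other indices $|A_r|\le\Delta^\kappa$, and $u_r$ takes at most $n/\Delta$ values. Put $\eta=\Delta^{-4\kappa}$. Consider a uniform point of $[z_r,u_r]$, discarding the fraction $\eta$ nearest to $u_r$. Given the pattern, this point lies in $\sigma_r$ and has density at most $\eta^{-2}/|\sigma_r|$. The tetrahedra $\sigma_r$ of different patterns have disjoint interiors. So the unconditional density is at most $\eta^{-2}\Delta^{3\kappa}/n$. The probability in (W3) is therefore at most $\eta^{-3}\Delta^{3\kappa-0.9}\le\Delta^{-\kappa}$.

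We have a witness, and Lemma \ref{le:witness} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:random}: the number of tetrahedra}

Fix an outcome for which all the sets $Y_j$ exist. Let $m_j$ be the number of tetrahedra of level $j$. We prove by downward induction that
\begin{equation}\label{eq:levels}
m_j\le2^{-j/10}m\qquad(j_0\le j\le j_1).
\end{equation}
Summing over $j$ then gives $m<m$, the desired contradiction.

Fix $j$ and put $Y=\bigcup_{r\ge j}Y_r$. A \emph{block} is a connected component, in the tree, of the nodes of level more than $j$ outside $Y$. The parent of a block is a tetrahedron that lies in $Y$ or has level at most $j$.

We claim that a downward path in a block, with all levels at most $h$, has at most $h^2$ nodes. We use induction on $h$, the case $h\le j$ being vacuous. Put $h'=\lceil20\log_2h\rceil$, so that $N_{h'}\ge h^4$. On a path with $h^2+1$ nodes, each level $i\ge h'$ occurs fewer than $k_3$ times. Otherwise the path would contain an $i$-pattern avoiding $Y_i$. The stretches between these nodes have at most $h'^2$ nodes each. Thus $h^2+1\le(k_3h+1)(h'^2+1)$, which is false for $h>j_0$. This proves the claim.

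Now consider a block with largest level $H$ and parent $\sigma$. Put $H'=\lceil20\log_2H\rceil$. If $\sigma\in Y$, let $r$ be maximal with $\sigma\in Y_r$, and replace $H'$ by $\max(H',N_r+1)$. Any $k_3$ nodes of the block of one level $i\ge H'$, together with their paths to $\sigma$, would form an $i$-pattern avoiding $Y_i$. So fewer than $k_3H$ nodes of the block have level at least $H'$. The other nodes form at most $3k_3H+1$ subtrees of depth at most $H'^2$. Hence the block has at most
\[
\exp(C\log^2H)+\exp(CN_r^2)
\]
nodes, where the second term is absent if $\sigma\notin Y$.

Delete $Y$, all blocks with parent in $Y$, and all blocks with $H\ge2j$. There are at most $m_H$ blocks with largest level $H$. By Lemma \ref{le:pattern} and induction, the number of deleted nodes is at most
\[
\sum_{r\ge j}\#Y_r\,\exp(CN_r^2)+\sum_{H\ge2j}m_H\exp(C\log^2H)\le2^{-j/6}m .
\]
What remains is a forest of at most $3\cdot2^{-j/6}m$ trees, with all levels below $2j\le N_j$.

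Merge each remaining block with its parent. The resulting groups have at most $s=\exp(C\log^2j)$ nodes, and their top nodes have level at most $j$. Repeatedly cut off a lowest group which, together with its remaining descendants, has at least $N_j/(4s)$ nodes. Each piece obtained in this way has at most $s+3s\cdot N_j/(4s)\le N_j$ nodes. Counting also the remnants of the trees, there are at most $4sm/N_j+3\cdot2^{-j/6}m$ pieces. They avoid $Y_j$, so each has fewer than $k_3$ nodes of level $j$. Therefore
\[
m_j\le2^{-j/6}m+k_3\big(4s\,2^{-j/5}+3\cdot2^{-j/6}\big)m\le2^{-j/10}m .
\]
This proves \eqref{eq:levels}, and hence Theorem \ref{th:random} with $C=\Delta_{j_0}$.\qed

\subsection{Appendix}

It remains to prove the selection lemma used in Lemma \ref{le:witness}.

\begin{lemma}\label{le:flat}
For all $C_1$ and $h$ there is $k$, with $k=1$ if $h=1$, such that the following holds for large $\Delta$ and then large $n$. Under a law $\nu$, let $u_1,\dots,u_k$ be random elements of an $n$-element set, each value having probability at most $\Delta^{C_1}/n$. Then there are a set $I$ of $h$ indices, an integer $t\ge n/\Delta^{C_1+1}$ and a law $\nu'\le\Delta^{\kappa/100}\nu$ with the following property. Under $\nu'$, each $u_r$ with $r\in I$ is within total variation distance $1/100$ of a uniform law on $t$ elements.
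\end{lemma}

\begin{proof}
Constants may depend on $C_1$ and $h$. Put $\Lambda=\Delta^{\kappa/(500h^2)}$ and $\Gamma=\Lambda^{2h}$. For a given outcome, the \emph{weight} of a variable is the probability of the value that it takes. With probability at least $1/2$, all $u_r$ have weight at least $1/(2kn)$.

For $k$ large enough, the pigeonhole principle gives $s\ge n/\Delta^{C_1}$, a set of $h^2$ indices, and an event of probability at least $c$ with two properties. On this event the weights of these $u_r$ lie in $[1/(\Lambda s),1/s]$. Also, the graph of the pairs $(u_r,u_{r'})$ of weight at least $1/(\Gamma s)$ is fixed. This graph contains a star on $h$ vertices or an independent set of size $h$. Let $I$ be the corresponding set of indices.

In the first case, regard $(u_r)_{r\in I}$ as a single variable $U_1$. On our event it takes at most $\Lambda's$ values, where $\Lambda'=\Lambda\Gamma^h$. In the second case, call the variables $U_1,\dots,U_h$ and put $\Lambda'=\Lambda$. Repeatedly discard any value of a variable whose remaining probability is less than $c/(2h\Lambda's)$. This removes probability at most $c/2$. Let $\nu_1$ be $\nu$ conditioned on what is left.

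Put $t=\lfloor s/\Lambda\rfloor$. Independently draw $t$ values of each $U_r$ from its law under $\nu_1$. For every combination $(v_r)$ of one draw per variable, restrict $\nu_1$ to the event that $U_r=v_r$ for all $r$, and multiply by
\[
\prod_r\big(t\,\nu_1(U_r=v_r)\big)^{-1}.
\]
Add up these measures. In the first case each draw receives mass exactly $1/t$. In the second case, $t$ times the mass attached to a draw of $U_1$ has conditional mean one. Grouping pairs of combinations by the draws that they share bounds its variance by
\[
\sum_{\emptyset\ne J\subset\{2,\dots,h\}}t^{-\#J}\max_v
\frac{\nu_1(U_r=v_r\text{ for }r\in J\cup\{1\})}{\prod_{r\in J\cup\{1\}}\nu_1(U_r=v_r)}
\le\frac{C\Lambda^{2h-1}}\Gamma=\frac C\Lambda .
\]
The same holds for the other variables. In both cases, the expected fraction of draws that share a coordinate with another draw of the same variable is at most $Ct/s\le C/\Lambda$.

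Fix draws for which this fraction and the mean square deviations are $O(1/\Lambda)$. Discard the draws with repeated coordinates, and normalize. The resulting law has $\nu$-density at most $C\Lambda^{2h^2+2}\le\Delta^{\kappa/100}$. After decreasing $t$ by a fraction $O(1/\Lambda)$, each of its marginals indexed by $I$ is within $O(\Lambda^{-1/2})$ of a uniform law on $t$ elements.
\end{proof}

\end{document}
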